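\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\title{The Coleman correspondence on compact Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove Coleman's correspondence between the massive Thirring model and the sine-Gordon model on every compact Riemann surface. It holds for all couplings $0<\beta<8\pi$, for all spin structures and for masses of any size.
\end{abstract}
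\maketitle

\section{Introduction}
In 1975 Coleman \cite{Col75} predicted that two quantum field theories in dimension two are equivalent. One is the massive Thirring model, a Dirac fermion with a current--current interaction of strength $\lambda$. The other is the sine-Gordon model, a scalar field with a cosine potential and a coupling $0<\beta<8\pi$. The parameters are related by $4\pi/\beta=1+\lambda/\pi$. On the plane, with an infrared cutoff and for small masses, versions of this prediction were proved by Fr\"ohlich and Seiler \cite{FS76} for $\beta<4\pi$, by Dimock \cite{Dim98} for $\beta=4\pi$, and by Benfatto, Falco and Mastropietro \cite{BFM09} for $\beta$ close to $4\pi$. At the free fermion point $\beta=4\pi$, Bauerschmidt and Webb \cite{BW24} removed the cutoff and the smallness assumption. Further results are surveyed in \cite[Section 1.3]{BW24}.

On a compact Riemann surface the prediction has topological content as well. The fermion depends on a spin structure, the boson takes values in a circle, and its winding sectors have to be summed with signs. The massless case was worked out by Alvarez-Gaum\'e, Bost, Moore, Nelson and Vafa \cite{ABMNV87} and by Freedman and Pilch \cite{FP89}; see \cite{KTT19} and \cite[Section III]{BCCN26} for the present form of the duality in physics. We know of no proof for a non-zero mass in genus at least two, even at $\beta=4\pi$. Here we prove the correspondence in every genus, in Coleman's whole range and without a smallness assumption.

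Let $X$ be a compact connected Riemann surface of genus $g\ge 0$ with a smooth conformal metric. We write $d(x,y)$ for the distance, $\Delta\ge 0$ for the Laplacian on functions and on one-forms, and $\|\cdot\|$ for the $L^2$-norm. We fix an even Schwartz function $W\ge 0$ whose Fourier transform is supported in $[-1,1]$, such that $w(s)=\int_s^\infty W(t)t\,dt$ satisfies $w(0)=1$. Both models depend on a spin structure $S$, a smooth real one-form $A$ and a mass $m\in C^\infty(X,\mathbb{C})$.

We begin with the fermion. Where the metric is $\varrho^2|dz|^2$, the Dirac operator $D_A\colon C^\infty(S)\to C^\infty(\overline S)$ sends $u\,dz^{1/2}$ to $2\varrho^{-1}(\partial_{\bar z}u-iA_{\bar z}u)\,d\bar z^{1/2}$. Suppose that it is invertible. Let $P(x,y)$ be the kernel of its inverse and let $P_\delta$ be the operator with kernel $P(x,y)1_{d(x,y)>\delta}$. The renormalized determinant of the massive Dirac operator is
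\begin{align}\label{equ_det}
\cD(S,A,m)={\det}_\zeta(D_A^*D_A)\lim_{\delta\to 0}\delta^{\|m\|^2/2\pi}\det(1+mP_\delta\overline mP_\delta^*).
\end{align}
By Theorem \ref{thm_free} below, it extends holomorphically to all complex one-forms $A$. We regularize the Thirring interaction $\frac\lambda2\int j\cdot j$ of the current $j$ by $\frac\lambda2\int j\cdot f(\varepsilon\sqrt\Delta)j$, where
$$f=\frac{w}{1+\gamma(1-w)},\qquad \gamma=\frac{\lambda}{\pi}>-\frac12.$$
This form factor decays rapidly and satisfies $0<f\le f(0)=1$. The Hubbard--Stratonovich formula then defines the Thirring partition function as
$$Z^{\mathrm{Th}}_\varepsilon(S,A,m)=\E\,\cD(S,A+\sqrt\lambda\,A',m),$$
where $A'$ is the centered real Gaussian one-form with covariance $f(\varepsilon\sqrt\Delta)$.

For the boson, let $\Lambda$ be the lattice of harmonic one-forms with periods in $2\pi\mathbb{Z}$. Let $\cX$ be the space of fields $\Phi=\Phi_0+\varphi$, where $\Phi_0\colon X\to\mathbb{R}/2\pi\mathbb{Z}$ has differential $\omega\in\Lambda$ and $\varphi\in H^{-1}(X)$ has mean zero. It is a complete separable metric space: fields with the same $\omega$ are compared in $H^{-1}(X)/2\pi\mathbb{Z}$, with distances truncated at $1$, and all other distances are $1$. We define a probability measure $\PP_{\beta,\varepsilon}$ on $\cX$ by three independent choices. The form $\omega$ has weight proportional to $e^{-\|\omega\|^2/2\beta}$, the additive constant in $\Phi_0$ is uniform, and $\varphi$ is Gaussian with covariance $\beta w(\varepsilon\sqrt\Delta)\Delta^{-1}$. For a real harmonic form $a$, let $L_a$ be the trivial unitary line bundle with the holomorphic structure $\overline\partial-ia^{0,1}$. We put
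\begin{gather*}
V_m(\Phi)=\int_X(me^{i\Phi}+\overline me^{-i\Phi})\,dx,\qquad J_A(\Phi)=\frac1{2\pi}\int_Xd\Phi\wedge A,\\
\chi_S(\Phi)=\chi_S(\omega)=(-1)^{h^0(S\otimes L_{\omega/2})-h^0(S)}.
\end{gather*}
Finally, a real functional $\cE$ of the mass is called \emph{$\ell$-local} if
$$\cE(m+m_1+m_2)+\cE(m)=\cE(m+m_1)+\cE(m+m_2)$$
whenever the supports of $m_1$ and $m_2$ have distance greater than $\ell$. With a constant $c_W>0$ that depends only on $W$ and is given in \eqref{equ_constants}, the correspondence reads as follows.

\begin{Thm}\label{thm_coleman}
Let $0<\beta<8\pi$, let $4\pi/\beta=1+\lambda/\pi$ and let $\ell>0$. There are $\ell$-local functionals $\cE_\varepsilon$ and $\cE'_\varepsilon$, independent of $S$ and $A$, such that the following holds for every $m\in C^\infty(X,\mathbb{C})$.
\begin{enumerate}
\item[(i)] As $\varepsilon\to0$, the measures $\exp(\varepsilon^{-\beta/4\pi}V_m-\cE_\varepsilon(m))\,\PP_{\beta,\varepsilon}$ converge weakly to a finite non-zero measure $\nu_m$ on $\cX$.
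\item[(ii)] For every spin structure $S$ and every smooth real one-form $A$,
$$\lim_{\varepsilon\to0}e^{-\cE'_\varepsilon(m)}Z^{\mathrm{Th}}_\varepsilon\bigl(S,A,c_W\varepsilon^{1-\beta/4\pi}m\bigr)=\int_{\cX}\chi_S\,e^{iJ_A}\,d\nu_m.$$
\end{enumerate}
\end{Thm}

The form $A$ is the source of the current and $m$ is the source of the two chiral densities. Thus (ii) identifies these fields with $*d\Phi/2\pi$ and $e^{\pm i\Phi}$ at the level of generating functions. The vacuum energies $\cE_\varepsilon$ and $\cE_\varepsilon'$ are local, so they do not couple sources with distant supports. At the free fermion point the vacuum energy is explicit.

\begin{Thm}\label{thm_free}
Let $c_\delta(m)=\bigl(\alpha_W+\frac{c_W^2}{2\pi}\log\frac1\delta\bigr)\|m\|^2$ with $\alpha_W$ as in \eqref{equ_constants}. There is a constant $c_X>0$, depending only on $X$ and its metric, such that
$$\cD(S,A,c_Wm)=c_X\lim_{\delta\to0}\int_\cX\chi_S\,e^{iJ_A}\exp\bigl(\delta^{-1}V_m-c_\delta(m)\bigr)\,d\PP_{4\pi,\delta}$$
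whenever $D_A$ is invertible. The limit exists for all smooth complex one-forms $A$ and is entire on every finite-dimensional space of them.
\end{Thm}

The proof has two parts. The first compares Taylor coefficients in the mass at $\beta=4\pi$. It uses Fay's identity \cite{Fay73} in the normed form given by Wilms \cite{Wil23}, and, as in that paper, Hadamard's inequality to bound the determinant in it. The second part is an ultraviolet estimate for a sine-Gordon model whose coupling depends on the scale. It allows us to sum the Taylor series. It also allows us to remove the cutoff from the Thirring model, which turns out to be a sine-Gordon model with coupling $4\pi$ below the scale $\varepsilon$ and $\beta$ above it.

Sine-Gordon measures in the whole range $\beta<8\pi$ were constructed by Dimock and Hurd \cite{DH00} for small masses, and recently by Bonnefont, Rajam\"aki and Vargas \cite{BRV26} for all masses; see also Radu \cite{Rad26}. The main new assertion of Theorem \ref{thm_coleman} is therefore (ii). We prove the ultraviolet estimate in full because we need it on a curved surface, with windings, and uniformly in the scale-dependent coupling. The use of the Polchinski equation goes back to Brydges and Kennedy \cite{BK87}. Its combination with martingales and Girsanov's theorem follows \cite{BG21,LRV23,Mey26}.

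There are $2^g$ more even than odd spin structures, so $\sum_S(-1)^{h^0(S)}\chi_S=2^g$. Hence Theorem \ref{thm_coleman} gives the law of $d\Phi$ in terms of fermions, without any vacuum energy.

\begin{Cor}
With $m_\varepsilon=c_W\varepsilon^{1-\beta/4\pi}m$ we have
$$\frac1{\nu_m(\cX)}\int_\cX e^{iJ_A}d\nu_m=\lim_{\varepsilon\to0}\frac{\sum_S(-1)^{h^0(S)}Z_\varepsilon^{\mathrm{Th}}(S,A,m_\varepsilon)}{\sum_S(-1)^{h^0(S)}Z_\varepsilon^{\mathrm{Th}}(S,0,m_\varepsilon)}.$$
\end{Cor}

We work with the regularization described above. We do not treat infinite volume limits or correlations of single spinor fields.

\subsection*{Outline}
Section \ref{sec_dirac} expresses the correlations of the massless fermion by the free boson. In Section \ref{sec_coulomb} we compare the two expansions in the mass. Section \ref{sec_bound} contains the ultraviolet estimate, and the two theorems are deduced in Section \ref{sec_proof}.

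\section{Dirac determinants on Riemann surfaces}\label{sec_dirac}
This section collects the exact formulas for the massless fermion. We first check that the limit \eqref{equ_det} exists. Since $|P(x,y)|=(2\pi d)^{-1}(1+O(d))$ with $d=d(x,y)$, the difference $\mathrm{Tr}(mP_\delta\overline mP_\delta^*)-\frac{\|m\|^2}{2\pi}\log\frac1\delta$ converges. The kernel of $mP_\delta\overline mP_\delta^*$ is $O(1+|\log d|)$ uniformly in $\delta$, so this operator converges in the Hilbert--Schmidt norm. We conclude by $\det(1+R)=\det_2(1+R)e^{\mathrm{Tr}R}$. If we replace $(m,\overline m)$ by $(tm,t\overline m)$, the convergence is locally uniform in $t\in\mathbb{C}$.

Let $\Omega$ be the period matrix for a symplectic basis of homology, let $Y=\mathrm{Im}\,\Omega$, and let $S_0$ be the corresponding theta characteristic. The norm of the theta function on $\mathrm{Pic}^{g-1}(X)$ is
$$\|\theta\|(S_0+\Omega u+v)=(\det Y)^{1/4}\Bigl|\sum_{n\in\mathbb{Z}^g}e^{\pi i(n+u)^t\Omega(n+u)+2\pi i(n+u)^tv}\Bigr|,\qquad u,v\in\mathbb{R}^g.$$
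For $g=0$ we set $\|\theta\|=1$. We write $A=a+d\sigma'+*d\sigma$ with $a$ harmonic, and $L=S\otimes L_a$. Then $D_A=e^{-\sigma+i\sigma'}D_ae^{\sigma-i\sigma'}$. We use the following known consequence of Quillen's curvature formula and the chiral anomaly \cite{Qui85,AMV86}:
\begin{align}\label{equ_quillen}
{\det}_\zeta(D_A^*D_A)=c_0\,\|\theta\|(L)^2\,e^{-\|d\sigma\|^2/2\pi},
\end{align}
where $c_0>0$ depends only on $X$ and its metric.

In this section and the next, $p=(p_1,\dots,p_{2n})$ stands for a configuration of distinct points $x_1,\dots,x_n,y_1,\dots,y_n$. The charge $e_j$ of $p_j$ is $1$ at the points $x_i$ and $-1$ at the points $y_i$.

\begin{Lem}\label{lem_fay}
There is a symmetric function $G\ge0$ on $X^2$ with the following properties. Its square is smooth, $G/d\to1$ at the diagonal, and $\log G(x,y)+2\pi\Delta^{-1}(x,y)$ is a smooth function of $x$ plus the same function of $y$. If $A=a$ is harmonic and $H^0(X,L)=0$, then
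$$|\det P(x_i,y_j)|=\frac{\|\theta\|\bigl(L+\sum_j(y_j-x_j)\bigr)}{(2\pi)^n\,\|\theta\|(L)}\prod_{i<j}G(p_i,p_j)^{e_ie_j}.$$
\end{Lem}
\begin{proof}
Multiplying the metric by $e^{2u}$ divides $|P(x,y)|$ by $e^{(u(x)+u(y))/2}$. If we multiply $G$ by this factor, all assertions are preserved. So it suffices to treat one metric. For $g=0$ we take the round metric and the chordal distance, and the formula is Cauchy's determinant.

For $g\ge1$ we take the Arakelov metric and the Arakelov--Green function $G$. Then $L$ is admissible. The identity \cite[(3.2)]{Wil23}, divided by $\prod_{i,j}G(x_i,y_j)$, says the following. If $s_j$ is a section of $L$ with a simple pole at $y_j$, normalized by $|s_j|(x)=\|\theta\|(L+y_j-x)/G(x,y_j)$, then
$$|\det s_j(x_i)|=\|\theta\|\Bigl(L+\sum_j(y_j-x_j)\Bigr)\|\theta\|(L)^{n-1}\prod_{i<j}G(p_i,p_j)^{e_ie_j}.$$
As $h^0(L+y_j)=1$, the section $P(\cdot,y_j)$ is a multiple of $s_j$. Comparing the poles shows that the factor has modulus $(2\pi\|\theta\|(L))^{-1}$.
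\end{proof}

The signs $\chi_S$ come from a classical Fourier expansion, cf.\ \cite{ABMNV87}.

\begin{Lem}\label{lem_fourier}
For every real harmonic form $a$,
$$\|\theta\|(S\otimes L_a)^2=2^{-g/2}\sum_{\omega\in\Lambda}\chi_S(\omega)\exp\Bigl(-\frac{\|\omega\|^2}{8\pi}+\frac i{2\pi}\int_X\omega\wedge a\Bigr).$$
\end{Lem}
\begin{proof}
To find the coefficient of $e^{2\pi i(k^tv+l^tu)}$ in $\|\theta\|(S_0+\Omega u+v)^2$, we integrate over $v$ and unfold the integral over $u$ to a Gaussian integral over $\mathbb{R}^g$. The result is
$$2^{-g/2}(-1)^{k^tl}\exp\bigl(-\tfrac\pi2(\overline\Omega k-l)^tY^{-1}(\Omega k-l)\bigr).$$
If $\omega\in\Lambda$ corresponds to the period $\Omega k-l$, the exponent is $-\|\omega\|^2/8\pi$, and $k^tl$ is the parity of $S_0\otimes L_{\omega/2}$. This proves the case $S=S_0$. A translation by the half period $(\Omega k'-l')/2$ changes the exponent of the sign to $(k+k')^t(l+l')-k'^tl'$ modulo $2$. This is the general case.
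\end{proof}

Let $\Phi_0$ be distributed as under $\PP_{4\pi,\delta}$ and put
$$T(p)=e^{-\|d\sigma\|^2/2\pi-2\sum_je_j\sigma(p_j)}\ \E\Bigl[\chi_S(\omega)\exp\Bigl(\frac i{2\pi}\int_X\omega\wedge a+i\sum_je_j\Phi_0(p_j)\Bigr)\Bigr].$$
This function extends smoothly to $X^{2n}$. It does not change if two coinciding points of opposite charge are deleted.

\begin{Pro}\label{pro_massless}
Let $c_X=2^{-g/2}c_0\sum_{\omega\in\Lambda}e^{-\|\omega\|^2/8\pi}$. If $D_A$ is invertible, then
$${\det}_\zeta(D_A^*D_A)\,|\det P(x_i,y_j)|^2=c_X(2\pi)^{-2n}\,T(p)\prod_{i<j}G(p_i,p_j)^{2e_ie_j}.$$
\end{Pro}
\begin{proof}
Passing from $a$ to $A$ multiplies $|\det P|^2$ by $e^{-2\sum e_j\sigma(p_j)}$. Choose a harmonic form $a'$ with $L_{a'}\cong\mathcal{O}_X(\sum(y_j-x_j))$. If $e^{-u+iv}$ is a meromorphic section of $L_{-a'}$ with divisor $\sum e_jp_j$, then $a'=-*du-dv$. Since $\int\omega\wedge*du=0$, Stokes' formula gives
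$$\frac1{2\pi}\int_X\omega\wedge a'\equiv\sum_je_j\Phi_0(p_j)\pmod{2\pi}.$$
Now combine \eqref{equ_quillen}, Lemma \ref{lem_fay} and Lemma \ref{lem_fourier} for $a+a'$.
\end{proof}

\section{Coulomb gas integrals}\label{sec_coulomb}
We now show that the two sides of Theorem \ref{thm_free} have the same Taylor coefficients in the mass. We use the finite range decomposition of \cite{Bau13}. Let $Q_r$ be the kernel of the positive semidefinite operator $r^2W(r\sqrt\Delta)$. On functions of mean zero we have $\int_\delta^\infty Q_r\frac{dr}r=w(\delta\sqrt\Delta)\Delta^{-1}$. For small $r$,
\begin{align}\label{equ_Q}
\begin{gathered}
Q_r(x,y)=0\ \text{ if }d(x,y)>r,\qquad|\nabla_x^j\nabla_y^kQ_r|\le C_{jk}r^{-j-k},\\
Q_r(x,y)=Q^0(d(x,y)/r)+O(r),
\end{gathered}
\end{align}
where $Q^0$ is the radial kernel of $W(\sqrt\Delta)$ on the plane, so that $Q^0(0)=1/2\pi$. These are standard consequences of finite propagation speed. Indeed, $W(r\sqrt\Delta)$ is an average of the wave operators $\cos(t\sqrt\Delta)$ with $|t|\le r$. Its kernel near $x$ depends only on the metric within distance $O(r)$ of $x$, and after rescaling this metric is Euclidean up to $O(r)$ in every $C^k$-norm. We define
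\begin{align}\label{equ_constants}
\begin{gathered}
k(t)=4\pi\int_t^1(Q^0(0)-Q^0(s))\frac{ds}s,\\
c_W=2\pi e^{-k(0)/2},\qquad\alpha_W=2\pi\int_0^1e^{k(t)-k(0)}t\,dt,
\end{gathered}
\end{align}
and we set $Z_\delta(t)=\int\chi_Se^{iJ_A}e^{t\delta^{-1}V_m}d\PP_{4\pi,\delta}$ for $t\in\mathbb{C}$.

\begin{Lem}\label{lem_taylor}
Let $A$ be real and $D_A$ invertible. As $\delta\to0$, every Taylor coefficient of $c_Xe^{-t^2c_\delta(m)}Z_\delta(t)$ at $t=0$ converges to that of $\cD(S,A,tc_Wm)$.
\end{Lem}
\begin{proof}
The uniform constant in $\Phi_0$ removes all terms of non-zero total charge. So $Z_\delta$ is even. Let $\sigma_\delta=w(\delta\sqrt\Delta)\sigma$, which is $\sigma+O(\delta)$ in $C^1$. The variable $J_A(\varphi)$ has variance $\langle d\sigma,d\sigma_\delta\rangle/\pi$, and its covariance with $\varphi(x)$ is $2\sigma_\delta(x)$ up to an additive constant. Hence the coefficient of $t^{2n}$ in $Z_\delta$ is
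\begin{gather*}
I_n=\frac1{n!^2}\int_{X^{2n}}\prod_im(x_i)\overline m(y_i)\,\bigl(T(p)+O(\delta)\bigr)\Pi(p)\,dp,\\
\Pi(p)=\delta^{-2n}\exp\Bigl(-2\pi\int_\delta^\infty\sum_{i,j}e_ie_jQ_r(p_i,p_j)\frac{dr}r\Bigr).
\end{gather*}
By neutrality, we may compute $\Pi$ with the covariance kernel $C_\delta=-2\log G-4\pi\int_0^\delta Q_r\frac{dr}r$. By \eqref{equ_Q}, this kernel equals $-2\log G$ if $d>\delta$, and $-2\log\delta+k(d/\delta)+O(\delta)$ if $d\le\delta$. Thus
\begin{align}\label{equ_Pi}
\Pi(p)=(1+O(\delta))\,e^{-nk(0)}\prod_{i<j}e^{-e_ie_jC_\delta(p_i,p_j)}.
\end{align}
On the fermionic side, the coefficient of $t^{2n}$ in $c_X^{-1}\det_\zeta(D_A^*D_A)\det(1+t^2c_W^2mP_\delta\overline mP_\delta^*)$ is
$$F_n=\frac{c_W^{2n}\det_\zeta(D_A^*D_A)}{c_X\,n!^2}\int_{X^{2n}}\prod_im(x_i)\overline m(y_i)\,|\det P_\delta(x_i,y_j)|^2\,dp.$$
We call two points \emph{close} if their distance is at most $\delta$. Let $F_n^0$ be the contribution to $F_n$ of the configurations without close pairs. On these configurations the integrands of $I_n$ and $F_n$ agree up to $O(\delta\Pi)$, by Proposition \ref{pro_massless} and \eqref{equ_Pi}.

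Let $d_j$ be the maximum of $\delta$ and the distance from $p_j$ to its nearest neighbour. We claim that
\begin{align}\label{equ_hadamard}
|\det P_\delta(x_i,y_j)|^2+\Pi(p)\le C_n\prod_jd_j^{-1}.
\end{align}
For the determinant this is Hadamard's inequality, applied once to the rows and once to the columns. For $\Pi$, note that a point with $d_j>r>\delta$ does not interact with the others through $Q_r$. As $Q_r$ is positive semidefinite, $\sum_{i,j}e_ie_jQ_r(p_i,p_j)\ge\sum_{d_j>r}Q_r(p_j,p_j)$, and we integrate over $r$.

We integrate \eqref{equ_hadamard} as in \cite{GP77}. The nearest neighbour graph consists of cycles of length two with trees attached. If we fix the graph and integrate from the leaves inwards, a tree edge contributes $O(1)$ and a cycle contributes $O(\log\frac1\delta)$. The total is $O(\log^n\frac1\delta)$. Suppose now that a third point lies within $\sqrt\delta$ of a close pair. Either one of the three points is on no cycle, and its edge contributes $O(\sqrt\delta)$. Or two of them lie on different cycles, and their relative position contributes $O(\delta)$. Such configurations therefore contribute $O(\delta^{1/3})$, and we discard them.

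In the remaining configurations the close pairs have distance at least $\sqrt\delta$ from all other points. If there is a close pair, the entries of $P_\delta$ involving its points are $O(\delta^{-1/2})$. So Hadamard's bound improves by a factor $\delta$, and $F_n=F_n^0+O(\delta^{1/3})$. A close pair of equal charges adds at least $1/2\pi$ to our lower bound for $\sum e_ie_jQ_r(p_i,p_j)$ when $C\delta<r<\sqrt\delta$. This improves the bound for $\Pi$ by a factor $O(\sqrt\delta)$, so we may discard such pairs too.

Finally, the interaction in \eqref{equ_Pi} of a close pair of opposite charges with all other points is $1+O(\sqrt\delta)$, and deleting the pair changes $T$ by $O(\delta)$. The integral over the pair gives the factor $\alpha_W\|m\|^2+O(\sqrt\delta)$. There are $\binom nj^2j!$ ways to choose $j$ such pairs. Hence
$$I_n=\sum_{j=0}^n\frac{(\alpha_W\|m\|^2)^j}{j!}F_{n-j}+O(\delta^{1/3}).$$
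The Taylor coefficients of $e^{-t^2c_\delta(m)}$ grow only like powers of $\log\frac1\delta$, and the lemma follows from \eqref{equ_det}.
\end{proof}

\section{Bounds for the sine-Gordon measure}\label{sec_bound}
This section proves the ultraviolet estimate. From the preceding sections it needs only \eqref{equ_Q}. We fix $4\pi\le\beta_*<8\pi$ and put $\kappa=2-\beta_*/4\pi\in(0,1]$. We choose an integer $N\ge4/\kappa$ and set $K=4^N$. Let $r_0\le1$ be any positive number such that $10Kr_0$ is less than the injectivity radius. Constants may depend on $r_0$.

A \emph{profile} is a step function $b\colon(0,r_0]\to[0,\beta_*]$ that vanishes near $0$. Let $\zeta_{s,r}$ be the smooth centered Gaussian field with covariance $\int_s^rb(t)Q_t\frac{dt}t$, and let $\zeta=\zeta_{0,r_0}$. We set
$$z(r)=\exp\Bigl(\frac1{4\pi}\int_r^{r_0}b(t)\frac{dt}t\Bigr),\qquad\tau(r)=r^2z(r).$$
Then $\tau(s)\le(s/r)^\kappa\tau(r)$ for $s\le r$, and $\tau(r)\le r^\kappa$.

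\begin{Pro}\label{pro_uv}
For every profile $b$ there is a real $2Kr_0$-local polynomial $\cE_b(m)$ in $(m,\overline m)$, of degree at most $N$ and without constant term, with the following properties. For a smooth map $\psi\colon X\to\mathbb{R}/2\pi\mathbb{Z}$, define a measure on $\cX$ by
$$\mu_{b,\psi}(F)=\E\bigl[F(\psi+\zeta)\exp\bigl(z(0)V_m(\psi+\zeta)-\cE_b(m)\bigr)\bigr].$$
Let $p>1$. There are $C,\kappa'>0$, independent of $\psi$ and of the profiles, and uniform for $m$ in bounded subsets of $C^1$, such that with $\Xi(\psi)=C\exp(C\|d\psi\|_{C^2}^{2-\kappa'})$ we have:
\begin{enumerate}
\item[(a)] $\mu_{b,\psi}(1)\ge\Xi(\psi)^{-1}$, and for every continuous $F\ge0$,
$$\mu_{b,\psi}(F)\le\Xi(\psi)\Bigl(\E\sup_{\|h\|_\infty\le C}F(\psi+\zeta+h)^p\Bigr)^{1/p}.$$
\item[(b)] If $b=b'$ on $(\rho,r_0]$, then $|\mu_{b,\psi}(F)-\mu_{b',\psi}(F)|\le\Xi(\psi)\rho^{\kappa'}$ for every $1$-Lipschitz function $F$ with $|F|\le1$.
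\item[(c)] If $b=4\pi1_{(\delta,r_0]}$ and $\delta\le r_0/2$, the homogeneous components of $\cE_b(m)$ are bounded by $C\log\frac1\delta$.
\end{enumerate}
\end{Pro}

We will solve the Polchinski equation up to order $N$ in the mass and cut the solution off where the field has a large gradient. Let $\xi_r$ be a centered Gaussian field with covariance $Q_r$. For functions of the field we define
$$\cL_rv=\tfrac12b(r)\,\E\,D^2v[\xi_r,\xi_r],\qquad\Gamma_r(v,v')=b(r)\,\E\bigl(Dv[\xi_r]\,Dv'[\xi_r]\bigr).$$

A \emph{density} of degree $n\le N$ at the point $x$ and the scale $r$ is an entire function $v$ of three complex $C^1$-functions $m_+,m_-,\phi$ on the closed ball $B(x,4^nr)$. We require that $v$ is homogeneous of degree $n$ in $(m_+,m_-)$ and that
\begin{align*}
v(m_+,m_-,\phi+c)&=v(e^{ic}m_+,e^{-ic}m_-,\phi)\quad(c\in\mathbb{C}),\\
v(m_+,m_-,-\phi)&=v(m_-,m_+,\phi).
\end{align*}
Then $v=\sum_{|q|\le n}v_{(q)}$, where the part of charge $q$ satisfies $v_{(q)}(\phi+c)=e^{iqc}v_{(q)}(\phi)$. We write $[\phi]_r=r\sup|\nabla\phi|$, with the supremum over the ball. The arguments are called \emph{$M$-bounded} if $|m_\pm|$, $[m_\pm]_r$, $|\mathrm{Im}\,\phi|$ and $[\mathrm{Im}\,\phi]_r$ are at most $M$. We write $v\prec t$ if there is a $p_0$ such that, for every $M$,
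$$|v|\le C_M\,t\,(1+[\phi]_r)^{p_0}$$
on $M$-bounded arguments. Here $p_0$ and $C_M$ must not depend on the point, the scales or the profiles. Such a bound passes to the parts $v_{(q)}$ by averaging over real $c$. By Cauchy's estimates it also passes to the derivatives in $\phi$, if a direction $\xi$ is measured by $\sup|\xi|+[\xi]_r$. By \eqref{equ_Q} and Sobolev's inequality, $\sup|\xi_r|+[\xi_r]_r$ and $[\zeta_{s,r}]_s$ have uniformly bounded moments of all orders.

The next lemma is a form of the contraction estimates in \cite{DH00}.

\begin{Lem}\label{lem_contraction}
Let $u\prec1$ be a density at the scale $s\le r$. Then
$$(\cT_{s,r}u)(\phi)=\E\,u(\phi+\zeta_{s,r})-\E\,u_{(0)}(\zeta_{s,r})$$
is a density at the scale $r$, and $\cT_{s,r}u\prec z(r)/z(s)$.
\end{Lem}
\begin{proof}
The symmetries are preserved because $\zeta_{s,r}$ is centered Gaussian. Let $h(y)=\E\,\zeta_{s,r}(x)\zeta_{s,r}(y)$. By \eqref{equ_Q} we have $[h]_s\le C$ and $e^{-h(x)/2}\le Cz(r)/z(s)$. For $q\ge1$, the Cameron--Martin formula, continued analytically to the shift $ih$, gives
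$$\E\,u_{(q)}(\phi+\zeta_{s,r})=e^{-(q-1/2)h(x)}\,\E\bigl[e^{-i\zeta_{s,r}(x)}u_{(q)}\bigl(\phi+\zeta_{s,r}+i(h-h(x))\bigr)\bigr].$$
This has the required size. For $q\le-1$ we shift by $-ih$.

For the neutral part, consider the entire function
$$F(t)=(\cT_{s,r}u_{(0)})\bigl(m_\pm(x)+t(m_\pm-m_\pm(x)),\ t(\phi-\phi(x))\bigr).$$
We have to bound $F(1)$. The function $\cT_{s,r}u_{(0)}$ vanishes for $\phi=0$. For constant $m_\pm$ it is a power of $m_+m_-$ times a function of $\phi$, and so it is even in $\phi$. Hence $F(0)=F'(0)=0$. For $|t|\le t_0=(r/s)(1+[\phi]_r)^{-1}$, all three arguments and their seminorms $[\cdot]_s$ are bounded in terms of $M$, so $|F(t)|\le C_M$. If $t_0\ge1$, the Schwarz lemma gives $|F(1)|\le C_Mt_0^{-2}$. If $t_0<1$, we use $|F(1)|\le C_M(1+[\phi]_r)^{p_0}$. In both cases $\cT_{s,r}u_{(0)}\prec(s/r)^2\le z(r)/z(s)$.
\end{proof}

We define densities $v_r^n(x)$, $u_r^n(x)$ and $c_r^n(x)$ recursively. We set $u^1_r=c_r^1=0$ and
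$$v_r^1(x)=z(0)\,e^{-\E\zeta_{0,r}(x)^2/2}\bigl(m_+(x)e^{i\phi(x)}+m_-(x)e^{-i\phi(x)}\bigr).$$
For $2\le n\le N$ we set
\begin{gather*}
u_r^n(x)=\frac12\sum_{j+k=n}\int_X\Gamma_r\bigl(v_r^j(x),v_r^k(y)\bigr)\,dy,\\
v_r^n=\int_0^r\cT_{s,r}u_s^n\,\frac{ds}s,\qquad c_r^n=\int_0^r\E\,(u_s^n)_{(0)}(\zeta_{s,r})\,\frac{ds}s.
\end{gather*}
The first integrand vanishes unless $d(x,y)\le(4^j+4^k+1)r$. In that case $B(y,4^kr)\subseteq B(x,4^nr)$, so these are indeed densities of degree $n$. The density $c^n_r$ does not depend on $\phi$. Away from the jumps of $b$, differentiation gives
\begin{align}\label{equ_flow}
r\partial_r(v_r^n+c_r^n)=\cL_rv_r^n+u_r^n.
\end{align}

\begin{Lem}\label{lem_densities}
The densities $v_r^n$, $u_r^n$ and $r\partial_rc_r^n$ are $\prec\tau(r)^nr^{-2}$. If $b=b'$ on $(\rho,r_0]$ and $r>\rho$, their differences for the two profiles are $\prec(\rho/r)^{\kappa/2}\tau(r)^nr^{-2}$.
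\end{Lem}
\begin{proof}
By \eqref{equ_Q}, the coefficient in $v_r^1$ is $z(r)e^{O(r)}$, and the coefficients for $b$ and $b'$ have the ratio $e^{O(\rho)}$. Let $n\ge2$. The bounds for $u_r^n$ follow by induction, since $y$ runs through a set of area $O(r^2)$. Lemma \ref{lem_contraction} gives
$$v_r^n\prec z(r)\int_0^r\tau(s)^{n-1}\frac{ds}s\le C\tau(r)^nr^{-2}.$$
For the difference we split the integral at $\rho$. For each profile the part $s<\rho$ gains a factor $(\rho/r)^\kappa$. For $s>\rho$ the operators $\cT_{s,r}$ agree, and we gain a factor $\int_\rho^r(\rho/s)^{\kappa/2}(s/r)^\kappa\frac{ds}s\le C(\rho/r)^{\kappa/2}$. Finally, $(v_r^n)_{(0)}$ vanishes at $\phi=0$. So by \eqref{equ_flow}, $r\partial_rc_r^n$ is the value of $(\cL_rv_r^n+u_r^n)_{(0)}$ at $\phi=0$.
\end{proof}

From now on $m_+=m$, $m_-=\overline m$, and $\phi$ is a local lift of a map $\Phi\colon X\to\mathbb{R}/2\pi\mathbb{Z}$. The densities are then real and independent of the lift. We put $v_r=\sum_nv_r^n$ and
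$$\cE_{b,r}=\sum_n\int_Xc_r^n(x)\,dx,\qquad\cE_b(m)=\cE_{b,r_0}.$$
This is a $2Kr_0$-local polynomial. In the situation of (c) we have $\tau(r)\le r$, and $c_r^n=0$ for $r<\delta$. So (c) follows from Lemma \ref{lem_densities}.

Let $p_0\ge1$ be an exponent for which all bounds of Lemma \ref{lem_densities} hold, and let $\eta=\kappa/(2p_0)$. The quadratic form
$$H_r(x,\Phi)=r^{2\eta}\int_{B(x,Kr)}\sum_{j=1}^3r^{2j-2}|\nabla^j\Phi|^2$$
increases with $r$. By Sobolev's inequality, $H_r(x,\Phi)\le2$ implies $[\Phi]_r\le Cr^{-\eta}$ on $B(x,Kr)$. Let $0\le\vartheta\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We define
$$\vartheta_r(x)=\frac1{\log2}\int_r^{2r}\vartheta(H_s(x,\Phi))\frac{ds}s,\qquad U_r(\Phi)=\cE_{b,r}+\int_X\vartheta_r(x)v_r(x)\,dx.$$
We call $x$ \emph{bad} if $H_{2r}(x,\Phi)\ge1$ and \emph{good} otherwise. Let $r^2\cN_r(\Phi)$ be the area of the bad set.

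\begin{Lem}\label{lem_residual}
The function $R_r=-r\partial_rU_r+\cL_rU_r+\frac12\Gamma_r(U_r,U_r)$ satisfies $|R_r|\le C(r^2+\cN_r)$. Moreover, uniformly in $\Phi$,
$$|U_r-\cE_{b,r}|\le Cr^{-2},\qquad\bigl|\nabla_y^jDU_r[Q_r(\cdot,y)]\bigr|\le Cr^{\kappa/2-j}\quad(0\le j\le3).$$
\end{Lem}
\begin{proof}
The cutoff $\vartheta_r(x)$ and its derivatives vanish unless $H_r(x,\Phi)\le2$. In that case $v_r^n(x)$, its first two derivatives in $\Phi$, $u_r^n(x)$ and $r\partial_rv_r^n(x)$ are $O(r^{(n-1/2)\kappa-2})$. This follows from Lemma \ref{lem_densities}, \eqref{equ_flow} and the choice of $\eta$. Further, $r\partial_r\vartheta_r$ is bounded, and $|D\vartheta_r[\xi]|^2+|D^2\vartheta_r[\xi,\xi]|\le CH_{2r}(x,\xi)$. This gives the last two bounds, as only points $x$ within $O(r)$ of $y$ contribute to $DU_r[Q_r(\cdot,y)]$.

We write $R_r$ as the integral of $(-r\partial_r+\cL_r)(\vartheta_rv_r+\sum_nc_r^n)(x)$ plus the double integral of $\frac12\Gamma_r((\vartheta_rv_r)(x),(\vartheta_rv_r)(y))$ over $d(x,y)\le5Kr$. At a bad point the first integrand is $O(r^{-2})$, which contributes $O(\cN_r)$. At a good point the cutoff is locally equal to $1$ as a function of $(r,\Phi)$. There the first integrand is
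$$-\sum_nu_r^n(x)=-\frac12\sum_{j+k\le N}\int_X\Gamma_r\bigl(v_r^j(x),v_r^k(y)\bigr)\,dy.$$
The terms in this sum depend only on $\Phi$ in $B(x,Kr)$, so they are $O(r^{-4})$ even if $y$ is bad. The integrand of the double integral is always $O(r^{-4})$. The pairs $(x,y)$ at distance at most $5Kr$ with a bad member have measure $O(r^4\cN_r)$, so they contribute $O(\cN_r)$. For pairs of good points the terms with $j+k\le N$ cancel. The others contribute $O(r^2r^{N\kappa-4})=O(r^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_uv}]
It remains to prove (a) and (b). The constants in $\Xi$ may change from line to line. We realize $\Phi_r=\psi+\zeta_{r,r_0}$ as a continuous process with independent increments as $r$ decreases, and we write $\Phi$ for its final value $\psi+\zeta$. We use It\^o's formula and Girsanov's theorem in the Hilbert space $H^6(X)$, see \cite{DZ14}. They apply because $b$ vanishes near $0$, and $U_r$ has bounded derivatives when $r$ is bounded away from $0$. For small $r$, depending on the sample, $U_r(\Phi_r)=z(0)V_m(\Phi)$. Hence
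\begin{align}\label{equ_ito}
e^{z(0)V_m(\Phi)}=e^{U_s(\Phi_s)+Y_s}\mathcal{M}_s,\qquad Y_s=\int_0^sR_r(\Phi_r)\frac{dr}r,
\end{align}
for $0<s\le r_0$. Here $\mathcal{M}_s$ is the stochastic exponential of $\int DU_r(\Phi_r)\,d\Phi_r$ over the scales $r<s$. Its conditional expectation given the larger scales is $1$.

Let $\QQ$ be the probability measure with density $\mathcal{M}_{r_0}$. Then
\begin{align}\label{equ_girsanov}
\mu_{b,\psi}(F)=e^{U_{r_0}(\psi)-\cE_b}\,\E_\QQ\bigl[F(\Phi)e^{Y_{r_0}}\bigr],
\end{align}
and the prefactor is bounded above and below. We have $\Phi_r=\psi+\tilde\zeta_r+h_r$, where the law of $(\tilde\zeta_r)$ under $\QQ$ is the original law of $(\zeta_{r,r_0})$, and
$$h_r(y)=\int_r^{r_0}b(t)\,DU_t(\Phi_t)[Q_t(\cdot,y)]\frac{dt}t.$$
By Lemma \ref{lem_residual}, $r^j|\nabla^jh_r|\le C$ for $0\le j\le3$, and $|h_0-h_s|\le Cs^{\kappa/2}$.

We claim that for every fixed $k>0$,
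\begin{align}\label{equ_Y}
\E_\QQ\,e^{k|Y_s|}\le\Xi(\psi),\qquad\E_\QQ|Y_s|\le\Xi(\psi)\,s.
\end{align}
It suffices to prove this with $\int_0^s\cN_r(\Phi_r)\frac{dr}r$ in place of $|Y_s|$. Let $r_1=c(1+\|d\psi\|_{C^2})^{-1/(1+\eta)}$ with a small $c>0$. The scales $r\ge r_1$ contribute at most $Cr_1^{-2}$, which is admissible for both bounds because $2/(1+\eta)<2$. For $r\le r_1$ we have $H_{2r}(x,\psi+h_r)^{1/2}\le Cr^\eta(1+r\|d\psi\|_{C^2})\le\frac14$. Therefore
$$\int_0^{r_1}\cN_r(\Phi_r)\frac{dr}r\le16\,\Theta^2,\qquad\Theta^2=\int_0^{r_1}\int_X\bigl(H_{2r}(x,\tilde\zeta_r)^{1/2}-\tfrac12\bigr)_+^2\,\frac{dx}{r^2}\frac{dr}r.$$
The $j$-th moment of $H_{2r}(x,\tilde\zeta_r)$ is $O(r^{2\eta j})$ for every $j$. So the expectation of the inner integral decays faster than any power of $r$. This gives the second bound in \eqref{equ_Y}, and also $\E_\QQ\Theta^2\le C$.

On functions of mean zero, the covariance of $\tilde\zeta_r$ is at most $\beta_*w(r\sqrt\Delta)\Delta^{-1}$, and the operators $(r^2\Delta)^{j-1}w(r\sqrt\Delta)$ are uniformly bounded. Hence a Cameron--Martin vector $(\upsilon_r)$ of norm $1$ of the process $(\tilde\zeta_r)$ satisfies $r^{2j-2}\|\nabla^j\upsilon_r\|^2\le C$ for $1\le j\le3$. It follows that $r^{-2}\int_XH_{2r}(x,\upsilon_r)\,dx\le Cr^{2\eta}$. Thus $\Theta$ is Lipschitz in the Cameron--Martin directions with constant $Cr_1^\eta\le Cc^\eta$. If $c$ is small in terms of $k$, Gaussian concentration gives $\E_\QQ e^{16k\Theta^2}\le C$. This proves \eqref{equ_Y}.

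Part (a) follows from \eqref{equ_girsanov} and \eqref{equ_Y} by the inequalities of Jensen and H\"older. For (b), we note that \eqref{equ_ito} implies
$$\E\bigl[F(\Phi_s)e^{U_s(\Phi_s)-\cE_b}\bigr]=e^{U_{r_0}(\psi)-\cE_b}\,\E_\QQ\bigl[F(\Phi_s)e^{Y_{r_0}-Y_s}\bigr].$$
We compare this with \eqref{equ_girsanov}. We use $|1-e^{-Y_s}|\le e^{|Y_s|}\min(1,|Y_s|)$, the bound for $h_0-h_s$, and $\E\|\zeta_{0,s}\|_{H^{-1}}^2\le Cs$, which follows from Weyl's law. By \eqref{equ_Y} and the Cauchy--Schwarz inequality,
\begin{align}\label{equ_approx}
\Bigl|\mu_{b,\psi}(F)-\E\bigl[F(\Phi_s)e^{U_s(\Phi_s)-\cE_b}\bigr]\Bigr|\le\Xi(\psi)s^{\kappa/2}.
\end{align}
Let $b=b'$ on $(\rho,r_0]$ and define $s$ by $\rho=s^{1+6/\kappa}$. By (a) we may assume that $s\le r_0$. The law of $\Phi_s$ is the same for both profiles. Since $(\rho/s)^{\kappa/2}=s^3$, Lemma \ref{lem_densities} shows that
$$U_s-\cE_b=\int_X\vartheta_sv_s\,dx-\sum_n\int_s^{r_0}\int_X\partial_rc_r^n\,dx\,dr$$
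changes by $O(s)$, uniformly in the field, when $b$ is replaced by $b'$. Now (b) follows from \eqref{equ_approx}, applied to $F$ and to the constant $1$.
\end{proof}

\section{Comparison of the two models}\label{sec_proof}
We can now prove the two theorems. We take $\beta_*=\max(\beta,4\pi)$ and choose $r_0$ as in Section \ref{sec_bound} with $2Kr_0<\ell$.

Let $\psi$ have the law $\PP_{\beta,r_0}$, and let $b_\varepsilon=\beta1_{(\varepsilon,r_0]}$. Then $\psi+\zeta$ has the law $\PP_{\beta,\varepsilon}$, since the uniform constant in $\psi$ absorbs the mean of $\zeta$. Also $z(0)=(r_0/\varepsilon)^{\beta/4\pi}$. We apply Proposition \ref{pro_uv} to the mass $\tilde m=r_0^{-\beta/4\pi}m$ and write $\mu_b=\E\mu_{b,\psi}$. By Fernique's theorem, $\Xi(\psi)$ has moments of all orders. So the measures $\mu_{b_\varepsilon}$ are Cauchy in the bounded Lipschitz norm, and their masses are bounded below. This proves part (i) of Theorem \ref{thm_coleman}, with $\cE_\varepsilon(m)=\cE_{b_\varepsilon}(\tilde m)$. More generally, for bounded Lipschitz functions $F$ we obtain
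\begin{align}\label{equ_universal}
|\mu_b(F)-\nu_m(F)|\le C_F\,\varepsilon^{\kappa'}\qquad\text{whenever }b=\beta\text{ on }(\varepsilon,r_0].
\end{align}

\begin{proof}[Proof of Theorem \ref{thm_free}]
Here $\beta=4\pi$. Let $A$ be real with $D_A$ invertible; such forms exist for every $S$. We regard $\cE_\delta(tm)$ as a polynomial in $t\in\mathbb{C}$ and consider the entire functions
$$\hat Z_\delta(t)=e^{-\cE_\delta(tm)}Z_\delta(t).$$
Since $V_m$ is real, $|Z_\delta(t)|\le\int e^{(\mathrm{Re}\,t)\delta^{-1}V_m}d\PP_{4\pi,\delta}$. Parts (a) and (c) of Proposition \ref{pro_uv} therefore give $|\hat Z_\delta(t)|\le\delta^{-C}$ for $|t|\le3$ and small $\delta$. Part (b) gives $|\hat Z_\delta-\hat Z_{\delta'}|\le C\delta^{\kappa'}$ on $[-2,2]$ for $\delta/2\le\delta'\le\delta$. We apply the two-constants theorem in the disc $|t|<3$ slit along $[-2,2]$. It shows that $|\hat Z_\delta-\hat Z_{\delta'}|\le C\delta^{\kappa'/2}$ on a fixed complex neighbourhood of $[-2,2]$. Hence $\hat Z_\delta$ converges uniformly there, and its Taylor coefficients converge.

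By Lemma \ref{lem_taylor}, the Taylor coefficients of $\hat Z_\delta(t)\exp(\cE_\delta(tm)-t^2c_\delta(m))$ converge as well, and the limit of the common constant term is not zero. Taking formal logarithms, we see that the polynomials $\cE_\delta(tm)-t^2c_\delta(m)$ converge. Thus $c_Xe^{-t^2c_\delta(m)}Z_\delta(t)$ converges near $[-2,2]$ to a holomorphic function with the Taylor series of $\cD(S,A,tc_Wm)$. For $t=1$ this is the asserted formula.

We have also shown that the measures $\nu^\delta=\exp(\delta^{-1}V_m-c_\delta(m))\PP_{4\pi,\delta}$ converge weakly to a non-zero measure. For a real one-form $A'$ we have
$$\int e^{J_{A'}}\,d\PP_{4\pi,\delta}\le Ce^{\|A'\|^2/2\pi},$$
by completing the square in the Gaussian integral and in the lattice sum. Moreover, $|J_{A'}(h)|\le C\|h\|_\infty\|A'\|_{C^1}$ for real functions $h$. Part (a) of Proposition \ref{pro_uv} and H\"older's inequality in $\psi$ give, for every $p>1$ and uniformly in $\delta$,
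\begin{align}\label{equ_moment}
\int e^{J_{A'}}\,d\nu^\delta\le C_p\exp\Bigl(\frac{p\|A'\|^2}{2\pi}+C_p\|A'\|_{C^1}\Bigr).
\end{align}
So for complex $A$ the functions $e^{iJ_A}$ are uniformly integrable and the limit exists. It is entire on finite-dimensional spaces by Vitali's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_coleman} (ii)]
We fix $\varepsilon<r_0$ and put $m'=\varepsilon^{1-\beta/4\pi}m$ and $F=\chi_Se^{iJ_A}$. This is a bounded Lipschitz function. We insert Theorem \ref{thm_free} for the mass $m'$ into the definition of $Z_\varepsilon^{\mathrm{Th}}$ and exchange the limit with the average over $A'$. For $\lambda\ge0$ this is justified by bounded convergence. For $\lambda<0$ we apply \eqref{equ_moment} to $\pm\sqrt{|\lambda|}A'$ with $p|\lambda|<\pi$. The resulting bound is integrable, because $A'$ is smooth and its covariance is at most $1$. The Gaussian integral over $A'$ gives
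\begin{align}\label{equ_thirring}
Z_\varepsilon^{\mathrm{Th}}(S,A,c_Wm')=c_X\lim_{\delta\to0}\int F\,e^{\delta^{-1}V_{m'}-c_\delta(m')}\,e^{-\frac\gamma{8\pi}\langle d\Phi,f_\varepsilon d\Phi\rangle}\,d\PP_{4\pi,\delta},
\end{align}
where $f_\varepsilon=f(\varepsilon\sqrt\Delta)$. We abbreviate $w_\varepsilon$ and $w_\delta$ in the same way.

The quadratic factor turns $\PP_{4\pi,\delta}$ into $n_\delta$ times a probability measure of the same type. Since $f_\varepsilon$ is of trace class, $n_\delta$ converges to some $n_0>0$. The new weight of $\omega$ is proportional to $e^{-(1+\gamma)\|\omega\|^2/8\pi}=e^{-\|\omega\|^2/2\beta}$. The new covariance of $\varphi$ is
$$\frac{4\pi w_\delta}{(1+\gamma f_\varepsilon w_\delta)\Delta}=\frac{4\pi(w_\delta-w_\varepsilon)}\Delta+\frac{k_\delta}\Delta,\qquad k_\delta=4\pi\Bigl(w_\varepsilon-\frac{\gamma f_\varepsilon w_\delta^2}{1+\gamma f_\varepsilon w_\delta}\Bigr).$$
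The multiplier $k_\delta$ is monotone in $w_\delta\in[0,1]$, and $f/(1+\gamma f)=w/(1+\gamma)$. So $k_\delta$ lies between $4\pi w_\varepsilon$ and $\beta w_\varepsilon$, and it tends to $\beta w_\varepsilon$. Hence the new measure is the law of an independent sum $\psi^\delta+\zeta$, where $\zeta$ has covariance $4\pi\int_\delta^\varepsilon Q_r\frac{dr}r$ and the Gaussian part of $\psi^\delta$ has covariance $k_\delta\Delta^{-1}$. We use the same harmonic part and the same normalized eigenfunction coefficients for all $\delta$. Then $\psi^\delta$ converges in probability in $C^3$ to a field $\psi^0$ with the law $\PP_{\beta,\varepsilon}$, and the norms $\|d\psi^\delta\|_{C^2}$ have uniform Gaussian tails.

We claim that $\psi^\delta$ may be replaced by $\psi^0$ in \eqref{equ_thirring}. We apply Proposition \ref{pro_uv} with $\varepsilon$ in place of $r_0$, the profile $4\pi1_{(\delta,\varepsilon]}$ and the mass $m'/\varepsilon$. Its vacuum energy differs from $c_\delta(m')$ by a convergent quantity, because both normalize $\int e^{\delta^{-1}V_{m'}}d\PP_{4\pi,\delta}$ to have a positive limit. Therefore the continuous functions
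$$\Psi_\delta(F,\psi)=\E\bigl[F(\psi+\zeta)\,e^{\delta^{-1}V_{m'}(\psi+\zeta)-c_\delta(m')}\bigr]$$
of $\psi$ converge uniformly on sets where $\|d\psi\|_{C^2}$ is bounded, and they are dominated by a multiple of $\Xi(\psi)$. It follows that $\E\Psi_\delta(F,\psi^\delta)$ and $\E\Psi_\delta(F,\psi^0)$ have the same limit, as claimed. The same argument shows that $\E\Psi_\delta(1,\psi^0)$ has a positive limit.

Now we return to the top scale $r_0$ and consider the profile
$$b_{\delta,\varepsilon}=4\pi1_{(\delta,\varepsilon]}+\beta1_{(\varepsilon,r_0]}.$$
Its Gaussian field, added to a field with the law $\PP_{\beta,r_0}$, has the law of $\psi^0+\zeta$. Moreover, $z(0)\tilde m=\delta^{-1}m'$. Hence
$$\E\Psi_\delta(F,\psi^0)=\exp\bigl(\cE_{b_{\delta,\varepsilon}}(\tilde m)-c_\delta(m')\bigr)\,\mu_{b_{\delta,\varepsilon}}(F).$$
By Proposition \ref{pro_uv}, the measures $\mu_{b_{\delta,\varepsilon}}$ have a non-zero limit as $\delta\to0$. Replacing $F$ by $1$, we see that the exponent converges. We define
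$$\cE_\varepsilon'(m)=\log(c_Xn_0)+\lim_{\delta\to0}\bigl(\cE_{b_{\delta,\varepsilon}}(\tilde m)-c_\delta(m')\bigr).$$
This functional is $\ell$-local and independent of $S$ and $A$. By \eqref{equ_thirring} and \eqref{equ_universal},
$$e^{-\cE'_\varepsilon(m)}Z_\varepsilon^{\mathrm{Th}}(S,A,c_Wm')=\lim_{\delta\to0}\mu_{b_{\delta,\varepsilon}}(F)=\nu_m(F)+O(\varepsilon^{\kappa'}),$$
where the implied constant does not depend on $\varepsilon$. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\end{document}
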